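\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\wt}{wt}

\title[Open invariants of Calabi--Yau 3-orbifolds with a circle action]{Open Gromov--Witten invariants of Calabi--Yau 3-orbifolds with a circle action: localization and mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

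\begin{abstract}
We prove open mirror symmetry in all genera for a class of Calabi--Yau 3-orbifolds that need not be toric. The only symmetry required is the one that defines open invariants by localization, a $\C^*$-action preserving the volume form. The quotient by this action is an ADE surface singularity. We show that the disc potential parametrizes an algebraic cameral curve of the same ADE type, and that the Eynard--Orantin recursion on this curve computes all open invariants. As an application we find the mirror family of $[\C^3/G]$ for every finite subgroup $G\subset U(2)\subset SU(3)$, and of all its projective crepant resolutions.
\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry predicts that the open $A$-model on a toric Calabi--Yau threefold is governed by an algebraic curve. Discs are counted by an abelian integral \cite{AV}, and surfaces with more handles or holes by the Eynard--Orantin recursion \cite{EO1,BKMP}. The invariants themselves are defined by localization, using a circle action that preserves the holomorphic volume form \cite{KL}. Brini and Cavalieri \cite{BC} set up this definition for $[\C^3/\Z_n]$. Their main theorem verifies the prediction for discs in $[\C^3/\Z_4]$ at one framing.

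The toric case has since been settled. Fang, Liu and Tseng \cite{FLT} treated discs in semi-projective toric Calabi--Yau 3-orbifolds. The statement in all genera is due to Eynard and Orantin \cite{EO2} for manifolds and to Fang, Liu and Zong \cite{FLZ1,FLZ2} for orbifolds; see \cite{FLYZ} for several branes. Beyond toric geometry, Borot and Brini \cite{BB} proposed Toda curves as mirrors of ADE quotients of the conifold, and Brini, Ma and Strachan \cite{BMS} proved a genus zero mirror theorem for ADE surfaces. The closest results to ours are those of Fang, Lan and Ma \cite{FLM} and Fang and Lan \cite{FL}; see also \cite{BM}. For $\Gamma$ binary dihedral, they compute the closed descendant invariants of $\C\times[\C^2/\Gamma]$ and of its resolution by a recursion on the type $D$ Toda curve.

In this paper we remove the toric hypothesis: the circle action that defines the invariants already produces the mirror curve.

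\begin{defn}\label{def:adm}
Let $\X$ be a smooth connected three-dimensional Deligne--Mumford stack with trivial generic stabilizer and a nowhere vanishing $3$-form. Let $T=\C^*$ act faithfully on $\X$, preserving the form. We call $\X$ \emph{admissible} if its coarse space is projective and birational over a normal affine $T$-variety $X_0$ with exactly one fixed point $o$, and no curve in $\X^T$ has a stacky point.
\end{defn}

The last condition is empty if $\X$ is a manifold or if $\X^T$ is finite. Isotropy groups may be non-abelian, and invariant curves may move in families. Semi-projective toric Calabi--Yau 3-orbifolds with generic framing are admissible. The surface $X_0\git T$ has a du Val singularity at $o$. Let $\h$ be the Cartan subalgebra, and $\chi_1,\dots,\chi_r$ the fundamental characters, of the simply connected group of the same ADE type. The open potentials $F_{g,n}$ of $\X$, defined in Section~\ref{sec:open}, take values in $\h^{\otimes n}$.

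\begin{thm}\label{thm:intro}
Let $\X$ be admissible. The derivative $y(U)$ of the disc potential, including its classical term, satisfies
\[
\chi_i\big(e^{y(U)}\big)=P_i(U),\qquad i=1,\dots,r,
\]
where each $P_i$ is a fractional power of $U$ times a Laurent polynomial. For all $g\ge0$ and $n\ge1$, the Eynard--Orantin correlator $\omega_{g,n}$ of this curve expands at $U=0$ to $(-1)^{g-1}d_1\cdots d_nF_{g,n}$, up to the usual singular terms when $2g-2+n\le0$. The closed moduli are periods of $y\,dU/U$, and the same periods normalize the Bergmann kernel.
\end{thm}

The precise statement is Theorem~\ref{thm:main}. For quotient singularities the curve can be written down. A finite subgroup of $SL(3,\C)$ commutes with a one-parameter subgroup exactly when it is conjugate to some $G\subset U(2)$, acting on $\det^{-1}\oplus\,\C^2$. Let $n_G$ be the number of scalar matrices in $G$. Then $T$ acts on $[\C^3/G]$ with weights $(2,-1,-1)/n_G$; for non-abelian $G$ this is the only choice up to inversion. The ADE type is that of $\Gamma=(G\cdot U(1))\cap SU(2)$. Write $\varpi_i$ for the fundamental weights and $\varpi_*$ for that of the central node. The weight $\nu$ below is minuscule or zero, and is specified in Section~\ref{sec:quot}.

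\begin{thm}\label{thm:quot}
For every finite $G\subset U(2)$, the mirror curves of $[\C^3/G]$ and of all projective crepant resolutions of $\C^3/G$ belong to the family
\begin{equation}\label{eq:family}
\chi_i(Y)=\sum_{\substack{e\in(\varpi_i,\nu)+\Z\\ 0\le e\le d_i}}a_{i,e}\,U^e,\qquad d_i=\frac{2n_G}{|\Gamma|}(\varpi_i,\varpi_*).
\end{equation}
For $[\C^3/G]$ the coefficients are convergent series in the twisted parameters $\tau$. The map $(\tau_0,\tau)\mapsto(a_{i,e}(\tau)\exp(e\tau_0))$ is a local biholomorphism to the space of all coefficients.
\end{thm}

For $G=\Z_4$ acting by scalars on $\C^2$, \eqref{eq:family} is the curve of \cite{BC}.

As in \cite{BC}, our open invariants are defined by a localization formula, and we construct no moduli space of bordered maps. Theorem~\ref{thm:intro} is an identity of formal series in the closed moduli; convergence is proved only for $[\C^3/G]$. Stacky or non-compact fixed curves are not treated.

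Unlike the proofs quoted above, ours takes no genus zero mirror theorem as input. We build the curve as the Mellin transform of the equivariant $J$-function, combining several known ideas. The transform is modelled on Iritani's Fourier analysis of equivariant quantum cohomology \cite{Ir3}, which follows a conjecture of Teleman. The link between disc functions and Gamma classes appears in \cite{BCR}. Cancellation of poles is familiar from \cite{AO}, and we prove it with the spaces that define shift operators \cite{Ir2}. The monodromy is computed by grade restriction windows \cite{HHP,HL,HS}. Equations of the shape \eqref{eq:family} occur in the work of Nekrasov and Pestun on quiver gauge theories \cite{NP}. The step from genus zero to higher genus follows \cite{Gi,Te,DOSS,FLZ2}.

\subsection{Plan of the paper}
Section~\ref{sec:A} defines the open invariants and compares them with those of \cite{BC}. Section~\ref{sec:B} describes the recursion on cameral curves and states the mirror theorem. We prove it for isolated fixed points in Section~\ref{sec:main} and add fixed curves in Section~\ref{sec:curves}. Section~\ref{sec:quot} treats $[\C^3/G]$. The Appendix proves the cancellation of poles.

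\section{The $A$-model side}\label{sec:A}

\subsection{The geometric set-up}
Let $\X^\pm$ be the closed substack of points $p$ such that $t\cdot p$ has a limit as $t^{\pm1}\to0$, and put $\N=\X^+\cup\X^-$. The intersection $\X^+\cap\X^-$ is the fibre over $o$, so it is proper. The stack $\X^\pm$ is the union of the Bia{\l}ynicki-Birula cells $\X^\pm_\sigma$ of the fixed components $\sigma$ \cite{AHR}. The tangent weights at $\sigma$ add up to zero, so the positive and negative parts $N_\pm$ of the normal bundle are both non-zero. Hence $\sigma$ is a point or a curve, and $\N\neq\X$. For an invariant substack $\mathfrak Y$, let $K(\mathfrak Y)$ be the Grothendieck group of $T$-equivariant coherent sheaves on it. We write $\theta$ for the standard character of $T$.

Near an isolated fixed point $\sigma$ with isotropy group $G_\sigma$, the stack $[\X/T]$ is \'etale locally $[\C^3/H_\sigma]$, where $H_\sigma\subset SL(3,\C)$ and $\theta:H_\sigma\to T$ has kernel $G_\sigma$. The cells are $[\X^\pm_\sigma/T]=[N_\pm/H_\sigma]$. The element $\mathsf t\in\operatorname{Lie}H_\sigma$ with $d\theta(\mathsf t)=1$ is central. It acts on an irreducible representation $\rho$ by a rational number $\wt\rho$. Irreducible representations of $H_\sigma$, up to twists by $\theta$, are the same as those of $G_\sigma$. For $k\in G_\sigma$ we diagonalize $k$ and $\mathsf t$ together on $\C^3$. We write $e^{2\pi ic_i}$, with $0\le c_i<1$, and $w_i$ for their eigenvalues. Thus $\sum c_i=\age k$ and $\sum w_i=0$. Let $\eta_\sigma$ be the sum of the positive $w_i$.

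Along a fixed curve $F$, faithfulness forces the line bundles $N_\pm$ to have weights $\pm1$. We write $c_\pm$ for their equivariant Chern classes and put $\eta_F=1$.

\subsection{The root system}\label{sec:roots}
The quotient $M_0=[(\X\setminus\X^-)/T]$ is an orbifold surface, and contracting the $3$-form with the generator of $T$ makes it symplectic. Its coarse space is a GIT quotient, projective and birational over $X_0\git T$. So it is a crepant partial resolution of a du Val singularity. Put
\[
\hL=K(\N\setminus\X^-)=K(\X^+)/K(\X^+\cap\X^-).
\]
This is the Grothendieck group of sheaves on $M_0$ supported over $o$. By the derived McKay correspondence \cite{KV,CT}, $\hL$ with its Euler form $(\,,)$ is an affine ADE root lattice. Its radical is generated by the class $\delta$ of a limit of free points. The kernel $L$ of the Euler characteristic $\chi(M_0,-)$ is the finite root lattice, and $\hL=L\oplus\Z\delta$.

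Let $\h=\operatorname{Hom}(\hL/\delta,\C)\cong L\otimes\C$, with Weyl group $W$. A functional $y$ on $\hL$ with $y(\delta)=2\pi i$ is determined by its restriction to $L$. We regard it as an element of $\h$ and write $e^y$ for its image in the torus $\h/2\pi iL$. Reflections in real roots of $\hL$ then generate the affine Weyl group, which preserves the functions $\chi_i(e^y)$.

Tensoring with $\theta$ acts on these functionals by $y\mapsto wy+2\pi i\nu$, where $\nu=\chi(M_0,\theta\otimes-)|_L$ lies in the weight lattice $L^\vee$. Here $L^\vee$ is the group of rank zero $K$-classes near the fibre over $o$, and the determinant identifies $L^\vee/L$ with the local class group. Twisting by a line bundle does not change the determinant of a rank zero class. So $w$ acts trivially on $L^\vee/L$, that is, $w\in W$. The class of $\nu$ is that of $\theta$.

\subsection{Closed invariants and Givental's formula}
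Equivariant invariants of $\X$ are defined by localization, and we set the equivariant parameter equal to $1$. The state space is $\HH=H^*_{\rm CR}(\X^T)$, with dual bases $\phi_a,\phi^a$ for the localized pairing. We write $f_{\sigma,k}$ for the coefficient of the sector $(\sigma,k)$ in $f\in\HH$.

Choose nef equivariant line bundles on the coarse space that form a numerical basis, with Chern classes $p_a$ and Novikov variables $Q_a$. Let $\tau$ be a general combination of the twisted sectors of age one. Double brackets sum over degrees and insertions of $\tau$. Put
\[
S_\phi(z)=Q^{p/z}\Big(\phi+\sum_a\Big\langle\!\!\Big\langle\phi,\frac{\phi_a}{z-\psi}\Big\rangle\!\!\Big\rangle_0\phi^a\Big),\qquad
J_{g,n}=\sum_{a_1,\dots,a_n}\Big\langle\!\!\Big\langle\frac{\phi_{a_1}}{z_1-\psi},\dots,\frac{\phi_{a_n}}{z_n-\psi}\Big\rangle\!\!\Big\rangle_g\bigotimes_iQ^{p/z_i}\phi^{a_i}.
\]
Throughout, $u=1/z$, and $m$ is a sufficiently divisible integer. By localization, each coefficient of $Q^{-p/z}S_\phi$ is a rational function of $u$ with poles in $\frac1m\Z\setminus\{0\}$.

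Let $\Omega$ be the cohomological field theory of $\X$ at $\tau$. With the usual unstable terms, the descendant--ancestor relation reads
\begin{equation}\label{eq:anc}
\begin{gathered}
J_{0,1}=zS_1,\qquad J_{0,2}=\frac{\sum_aS_{\phi_a}(z_1)\otimes S_{\phi^a}(z_2)}{z_1+z_2},\\
J_{g,n}=\sum_{a_1,\dots,a_n}\int_{\overline M_{g,n}}\Omega_{g,n}(\phi^{a_1},\dots,\phi^{a_n})\bigotimes_i\frac{S_{\phi_{a_i}}(z_i)}{z_i-\psi_i}.
\end{gathered}
\end{equation}

\begin{prop}\label{prop:GT}
Suppose that $\X^T$ is finite. Then $\Omega$ is semisimple, with normalized idempotents $e_\rho$ indexed by the irreducible representations of the groups $G_\sigma$. Its Givental--Teleman matrix $R(z)=\sum R_lz^l$ and canonical coordinates $\mathsf u_\rho=p|_\sigma\log Q+O(Q,\tau)$ satisfy
\begin{equation}\label{eq:GT}
\sum_{(k)}\frac{\chi_\rho(k^{-1})}{|C(k)|}\prod_iw_i^{c_i-\frac12}\,\Delta_k(z)\,S_\phi(z)_{\sigma,k}=e^{\mathsf u_\rho/z}\,(\phi,R(z)e_\rho).
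\end{equation}
Here $(k)$ runs over conjugacy classes, $C(k)$ is the centralizer, negative weights have argument $\pi$, coefficients are expanded at $z=0$, and
\[
\Delta_k(z)=\exp\Big(-\sum_i\sum_{l\ge1}\frac{B_{l+1}(c_i)}{l(l+1)}\frac{z^l}{w_i^l}\Big).
\]
\end{prop}

\begin{proof}
The argument is standard; compare \cite{Gi,FLZ2}. At $Q=\tau=0$, the classes $\prod w_i^{-c_i}\mathbf 1_k$ multiply like the class sums of $G_\sigma$, so the algebra is semisimple. By Tseng's quantum Riemann--Roch theorem \cite{Ts}, $R$ at this point is the adjoint of the diagonal operator $\Delta$. This gives \eqref{eq:GT} to leading order. By Teleman's theorem \cite{Te}, $\Omega$ has a unique $R$-matrix over $\C[[Q,\tau]]$, and $R(z)e_\rho e^{\mathsf u_\rho/z}$ solves the quantum differential equation. So does the left side of \eqref{eq:GT}, viewed as a functional of $\phi$. A solution of the form $Q^{p|_\sigma/z}$ times a power series over $\C((z))$ is determined by its constant term.
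\end{proof}

\subsection{The localization formula for open invariants}\label{sec:open}
For $E\in K(\N)$ and an $\HH$-valued function $f(z)$, define $Z(E,f)=\sum_\sigma Z_\sigma(E,f)$ as follows. An isolated fixed point contributes
\begin{equation}\label{eq:Z}
Z_\sigma(E,f)=\sum_{(k)}\frac{\chi_E(k^{-1}e^{2\pi iu\mathsf t})}{|C(k)|}\,(-u)^{-\age k}\prod_i\Gamma(c_i-w_iu)\;f_{\sigma,k}(1/u),
\end{equation}
where $\chi_E$ is the character of the derived restriction $E|_\sigma$. A fixed curve contributes
\[
Z_F(E,f)=-\frac1u\int_F\operatorname{ch}(E)\,\Gamma(1-uc_1(F))\,\Gamma(-uc_+)\,\Gamma(-uc_-)\,f(1/u),
\]
where the equivariant Chern roots in $\operatorname{ch}(E)$ are multiplied by $2\pi iu$. For $f=S_1$ this is an equivariant version of the central charge of \cite{Ir1}. The following fact is proved in the Appendix.

\begin{prop}\label{prop:poles}
If $E$ is supported on $\X^-$, then $Z(E,S_\phi)$ has no pole at $u>0$. If $E$ is supported on $\X^+$, it has no pole at $u<0$. If $E$ is supported on $\X^+\cap\X^-$, then $Z(E,S_1)$ is also regular at $u=0$.
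\end{prop}

\begin{defn}\label{def:open}
For $E\in K(\X^+)$ let
\[
\M f(E)=-\frac1{2\pi i}\sum_{d>0}\Res_{u=d}Z(E,f)\,U^u,\qquad y^{\rm cl}(E)=-\frac1{2\pi i}\Res_{u=0}Z(E,S_1)\,U^u .
\]
The \emph{genus $g$, $n$-hole open potential} is $F_{g,n}(U_1,\dots,U_n)=\M^{\otimes n}J_{g,n}$. We put
\[
y=y^{\rm cl}+\M S_1=y^{\rm cl}+U\partial_UF_{0,1}.
\]
\end{defn}

By \eqref{eq:anc} and Proposition~\ref{prop:poles}, these depend only on classes in $\hL$. Lemma~\ref{lem:series} will show that $F_{g,n}$ vanishes on $\delta$ and that $y(\delta)=2\pi i$.

\begin{rem}
For $\X=[\C^3/G]$ this is the localization formula of \cite{BC}. Let the brane lie on an axis of weight $w_0>0$, and put $a_i=c_i-w_id$. The corresponding Gamma factor has a pole at $u=d$ when $a_0=-l$ is an integer. This is the congruence between winding and twisting of \cite{BC}. Set
\[
D_k(d)=\frac{d^{-\age k}}{|C(k)|\,w_0\,l!}\,\frac{\Gamma(a_2)}{\Gamma(1-a_1)} .
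\]
For cyclic $G$, with the weights of \cite{BC}, this is their disc function at $\hbar=1$. Take $E=\rho\otimes\mathcal O_{\X^+}$ and $\gamma=k^{-1}e^{2\pi id\mathsf t}$. The reflection formula shows that the coefficient of $f_k(1/d)U^d$ in $\M f(E)$ is
\[
(-1)^{\age k+l+1}\,\varepsilon\,\chi_\rho(\gamma)\,D_k(d).
\]
Here $\varepsilon=2i\sin\pi a_1$ if $w_1,w_2<0$, and $\varepsilon=e^{\pi ia_1}$ if $w_1<0<w_2$. In the second case, if $a_2$ is an integer, the poles of two axes merge and $\varepsilon$ acquires a factor $-w_1/w_2$. So $F_{g,n}$ attaches one disc function to each descendant insertion, as in \cite{BC}, and records the boundary monodromy in the McKay basis.
\end{rem}

\section{The $B$-model side}\label{sec:B}

\subsection{Cameral curves}
Give the variables $Q,\tau$ positive valuations that are linearly independent over $\mathbb Q$. Write $s^\lambda$ for the monomial with rational exponents and valuation $\lambda$. The series $\sum c_js^{\lambda_j}$ with $\lambda_j\to\infty$ form a complete, algebraically closed field $\Lambda$, which contains $\C[[Q,\tau]]$.

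Let $P_i\in U^{(\varpi_i,\nu)}\Lambda[U^{\pm1}]$, and suppose that the solutions $Y$ of
\begin{equation}\label{eq:cameral}
\chi_i(Y)=P_i(U),\qquad i=1,\dots,r,
\end{equation}
are regular elements of the torus for generic $U$. The \emph{cameral curve} $\Sigma$ is the smooth complete model of \eqref{eq:cameral} in the variables $(U^{1/m},Y)$. It is a possibly disconnected Galois cover of the $U$-line with group $W\times\mu_m$. The generator of $\mu_m$ multiplies $Y$ by $e^{2\pi i\nu}$ and acts trivially on $\h$. Unless we say otherwise, functions and forms on $\Sigma$ are $\h$-valued and equivariant. We put $x=-\log U$ and $y=\log Y$. On forms, $\partial_x\omega$ means $d(\omega/dx)$.

\begin{defn}
A \emph{regular} cameral curve is a curve $\Sigma$ with the following data over each branch value $U\ne0,\infty$: a point of the fibre, and mutually orthogonal roots $\alpha$ such that the product of their reflections generates its stabilizer and each $e^{\alpha}(Y)-1$ has a simple zero there. The resulting pairs $(q_\rho,\alpha_\rho)$ are the \emph{branch points}.
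\end{defn}

Near $q_\rho$ we use the coordinate $\zeta_\rho=\sqrt{2(x-x_\rho)}$, and $y(\alpha_\rho)$ denotes the branch that vanishes at $q_\rho$.

A \emph{Bergmann kernel} is a symmetric $\h\otimes\h$-valued bidifferential $B$, equivariant in each variable, with the following poles. Locally it differs by a holomorphic form from the sum of the Galois translates of $\mathsf C\,d\zeta_1d\zeta_2/(\zeta_1-\zeta_2)^2$, where $\mathsf C$ is the Casimir tensor. Averaging a scalar Bergmann kernel gives one. Let $V(B)$ be the span of the Taylor coefficients in $\zeta_\rho(q)$ of the forms $B(\,\cdot\,,q)(\alpha_\rho)$, for all $\rho$.

\subsection{The Eynard--Orantin recursion}
Put $\omega_{0,1}=y\,dx$, $\omega_{0,2}=B$, and
\begin{equation}\label{eq:TR}
\begin{aligned}
\omega_{g,n+1}(p,I)=-\frac18\sum_\rho\Res_{q=q_\rho}&\frac{\int_{q_\rho}^qB(p,\cdot)(\alpha_\rho)}{y(\alpha_\rho)\,dx(q)}\Big[\omega_{g-1,n+2}(q,q,I)\\
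&+\sideset{}{'}\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\omega_{g_1,|I_1|+1}(q,I_1)\,\omega_{g_2,|I_2|+1}(q,I_2)\Big](\alpha_\rho,\alpha_\rho).
\end{aligned}
\end{equation}
The prime excludes $\omega_{0,1}$, and the roots are paired with the two factors at $q$. The symbol $B(q,q)$ means the value on the diagonal of $B-\mathsf C\,dx_1dx_2/(x_1-x_2)^2$. Equivariant recursions of this kind appear in \cite{Mi,GKL}.

Formula \eqref{eq:TR} is the recursion of \cite{EO1} on a union of discs, with odd parts $\frac12y(\alpha_\rho)$ for $y$ and $\frac14B(\alpha_\rho,\alpha_{\rho'})$ for the kernel. In type $A$ it is the usual recursion on the plane curve whose coefficients are the $P_i$. The following theorem is local, so it applies to \eqref{eq:TR}.

\begin{thm}[\cite{Ey,DOSS}]\label{thm:DOSS}
Let $\Omega$ be a semisimple cohomological field theory with flat unit and matrix $R$, whose normalized idempotents $e_\rho$ are indexed by the branch points. Put
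\[
\Phi_{\phi,\rho}(x)=-i\sqrt{2\pi}\sum_{l\ge0}(-1)^l(\phi,R_le_\rho)\frac{(x-x_\rho)^{l+1/2}}{\Gamma(l+3/2)}.
\]
Suppose that there are forms $\vartheta_\phi\in V(B)$, linear in $\phi$, such that
\begin{gather}
y(\alpha_\rho)=\Phi_{1,\rho},\qquad \vartheta_\phi(\alpha_\rho)=-\Phi_{\phi,\rho}''\,dx\qquad\text{near }q_\rho,\label{eq:local}\\
(\partial_{x_1}+\partial_{x_2})B=\sum_\rho\vartheta_{e_\rho}\otimes\vartheta_{e_\rho}.\label{eq:rauch}
\end{gather}
Then for $2g-2+n>0$
\begin{equation}\label{eq:DOSS}
\omega_{g,n}=(-1)^{g-1}\sum_{\rho_i,l_i}\int_{\overline M_{g,n}}\Omega_{g,n}(e_{\rho_1},\dots,e_{\rho_n})\bigotimes_i\psi_i^{l_i}(-\partial_x)^{l_i}\vartheta_{e_{\rho_i}}.
\end{equation}
\end{thm}

The usual normalization has $-iy$ and $i\vartheta$ in place of $y$ and $\vartheta$, which accounts for the sign.

\subsection{The mirror theorem}

\begin{thm}\label{thm:main}
Let $\X$ be admissible, and let $y$ be the series of Definition~\ref{def:open}.
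\begin{enumerate}
\item[(i)] The series $P_i=\chi_i(e^y)$ lies in $U^{(\varpi_i,\nu)}\Lambda[U^{\pm1}]$. The cameral curve $\Sigma$ is regular, with $\dim\HH$ branch points.
\item[(ii)] There is a Bergmann kernel $B$ such that, at the point over $U=0$ defined by $y$,
\[
\omega_{g,n}=(-1)^{g-1}d_1\cdots d_nF_{g,n}
\]
for all $g\ge0$ and $n\geq1$. Here $y^{\rm cl}dx$ is subtracted from $\omega_{0,1}$, and the polar part in the coordinate $U^{1/m}$ is subtracted from $\omega_{0,2}$.
\item[(iii)] The periods of $y\,dx$ defined in Sections~\ref{sec:periods} and~\ref{sec:curvewall} recover the flat coordinates $(\log Q,\tau)$. The periods of the forms in $V(B)$ vanish, and this determines $B$. Every non-constant first order deformation of $y$ that is bounded at $U=0,\infty$ changes some period.
\end{enumerate}
\end{thm}

The proof establishes \eqref{eq:DOSS} for the theory of $\X$. The recursion therefore also computes all closed equivariant ancestor invariants with $n\ge1$.

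\section{The main case: isolated fixed points}\label{sec:main}

In this section $\X^T$ is finite.

\subsection{Walls and windows}
Define the \emph{radius} of $\sigma$ as $\prod_i|w_i|^{w_i}\,Q^{-p|_\sigma}\in\Lambda$. We order radii by regarding $s$ as a positive infinitesimal. If an orbit runs from $\sigma$ at $t=0$ to $\sigma'$ at $t=\infty$, then $p|_\sigma-p|_{\sigma'}$ is a positive multiple of its degree. So the radius drops by a factor of positive valuation.

A \emph{wall} is the set of fixed points with a given radius. Number the walls $1,\dots,\ell$ by increasing radius. The union of the $\X_\sigma^+$ over walls $\le j$ is closed, and so is the union of the $\X^-_\sigma$ over walls $>j$. Let $\X_j$ be the complement of both, and put
\[
M_j=[\X_j/T],\qquad\hL_j=K(\N\cap\X_j).
\]
Thus $\hL_0=\hL$. Let $E_\delta\in K(\N)$ be the class of a flat limit of free closed orbits. These orbits miss the fixed points, so $E_\delta|_\sigma=0$ for all $\sigma$. The image of $E_\delta$ in $\hL$ is $\delta$, and we write $\delta$ for its image in each $\hL_j$.

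Fix a wall $j$. For $\sigma$ in it and an irreducible representation $\rho$ of $H_\sigma$, choose classes $A_\rho^\pm$, supported on the closure of $\X^\pm_\sigma$, with
\[
A^+_\rho|_\sigma=\rho\cdot\lambda_{-1}(N_-^\vee),\qquad A^-_\rho|_\sigma=\rho\cdot\lambda_{-1}(N_+).
\]
They restrict to zero at the other points of the wall. Let $\alpha_\rho\in\hL_{j-1}$ be the image of $A_\rho^+$, and put $b_\rho=\wt\rho+\eta_\sigma/2$.

Let $\X'$ be the open substack formed by $\X_{j-1}$, $\X_j$ and the points of the wall. For a real number $b$ different from all $b_\rho$, define the \emph{window} $K_b\subset K(\N\cap\X')$. It consists of the classes whose restriction to each $\sigma$ in the wall has weights in $(b-\eta_\sigma/2,b+\eta_\sigma/2)$. The next lemma is the $K$-theoretic form of results in \cite{HL,HS}.

\begin{lemma}\label{lem:window}
The window $K_b$ maps isomorphically onto both $\hL_{j-1}$ and $\hL_j$. The resulting map $\iota_b:\hL_{j-1}\to\hL_j$ is an isometry and preserves $\delta$. The $\alpha_\rho$ with a given value of $b_\rho$ are mutually orthogonal real roots. When $b$ crosses this value, $\iota_b$ is composed with the product of their reflections, and classes orthogonal to them lie in both windows.
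\end{lemma}

\begin{proof}
The kernel of $K(\N\cap\X')\to\hL_j$ is spanned by the $A^+_\rho$, and that of the map to $\hL_{j-1}$ by the $A^-_\rho$. The lowest term of $A^\pm_\rho|_\sigma$ is $\rho$. The highest is $(-1)^{\operatorname{rk}N_\mp}\rho\det N_+$, of weight $\wt\rho+\eta_\sigma$. Division with remainder gives the first claim.

The local cohomology of a class $\mathcal G$ along $\X^+_\sigma$ has character $\pm\mathcal G|_\sigma\cdot\det N_-\cdot\operatorname{Sym}(N_+^\vee\oplus N_-)$. Its invariant part is finite-dimensional, and is zero if $\mathcal G|_\sigma$ has weights in $(-\eta_\sigma,\eta_\sigma)$. The same holds along $\X^-_\sigma$. Apply this to $\mathcal G=E^\vee\otimes E'$ with $E,E'\in K_b$. It shows that the Euler forms of $M_{j-1}$ and $M_j$ both agree with that of $[\X'/T]$. Also, $E_\delta$ lies in every window.

Now take $b$ just below a value $b_\rho$, and let $E\in K_b$. The class $\alpha_\rho$ is $\rho\otimes\mathcal O$ on $[(N_+\setminus0)/H_\sigma]$. So $(E,\alpha_\rho)$ is the invariant part of
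\[
E|_\sigma^\vee\cdot\rho\cdot\big(\operatorname{Sym}N_+^\vee\pm\det N_+\operatorname{Sym}N_+\big).
\]
The weights of $E|_\sigma^\vee\cdot\rho$ lie in $(-\eta_\sigma,0]$, so this is the multiplicity of $\rho$ in $E|_\sigma$. Hence classes orthogonal to the $\alpha_\rho$ lie in both windows.

The ranks of $N_+$ and $N_-$ have opposite parity. So $\alpha_\rho$ is represented by $A^+_\rho+A^-_\rho$ in the lower window and by $A^+_\rho-A^-_\rho$ in the upper one. It follows that $(\alpha_{\rho'},\alpha_\rho)=2\delta_{\rho\rho'}$, and that $\iota_b(\alpha_\rho)$ changes sign.
\end{proof}

We fix one $b$ for each wall and use the $\iota_b$ to identify every $\hL_j$ with $\hL$.

\subsection{Expansions between the walls}
Let $f$ be $S_1$ or $u^2S_\phi$. In the second case each $Z_\sigma(E,f)$ is regular at $u=0$. Indeed $E$ has rank zero, so the factors in \eqref{eq:Z} that multiply $f$ have at most a double pole. For $E\in K(\N)$ put
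\[
\M_jf(E)=-\frac1{2\pi i}\Big(\sum_{\text{walls}>j}\ \sum_{u>0}-\sum_{\text{walls}\le j}\ \sum_{u\le0}\Big)\Res Z_\sigma(E,f)\,U^u,
\]
and define
\[
y_j=y^{\rm cl}+\M_jS_1,\qquad\vartheta_{\phi,j}=-\M_j(u^2S_\phi)\,dx.
\]
Here $y^{\rm cl}$ is pulled back from $\hL$. Note that $y_0=y$ and $\vartheta_{\phi,0}=d\M(uS_\phi)$.

\begin{lemma}\label{lem:series}
\begin{enumerate}
\item[(a)] The series $y_j$ and $\vartheta_{\phi,j}$ factor through $\hL_j$.
\item[(b)] We have $y_j(\delta)=2\pi i$ and $\vartheta_{\phi,j}(\delta)=0$.
\item[(c)] The series $\vartheta_{\phi,j}$ contains no logarithms. Those in $y_j(E)$ form a linear function of $\log U$ and $\log Q_a$, whose coefficients are the degrees of $\theta$ and $p_a$ on $E\in\hL_j$.
\item[(d)] No real root $\alpha$ has $y(\alpha)=0$ identically.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that $E$ is supported on the cells $\X^-_\sigma$ of walls $>j$. It restricts to zero at the other walls, and $y^{\rm cl}(E)=0$. So only the residues of the total $Z(E,f)$ at $u>0$ occur, and they vanish by Proposition~\ref{prop:poles}. If $E$ is supported on the cells $\X^+_\sigma$ of walls $\le j$, the residues at $u<0$ vanish for the same reason, and the residue at $0$ cancels $y^{\rm cl}(E)$.

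(b) All $Z_\sigma(E_\delta,f)$ vanish, so we only need $y^{\rm cl}(\delta)$. Take a sheaf of length $e$ at a point of $M_0$ with stabilizer $\Gamma'$. Lift it to a class $E$ supported on the closure of the corresponding orbit. The equivariant volume of this half-line is $1/|\Gamma'|$. The untwisted sector of $Z(E,S_1)$ therefore has polar part $-(2\pi i)^2e/(|\Gamma'|u)$ at $u=0$.

In a twisted sector, homogeneity gives $(S_1)_{\sigma,k}=O(u^{\age k})$. So there is a pole only if $k$ fixes a line, and its residue is a multiple of $\tau_k\chi_E(k^{-1})$. This trace is constant along the line. It is thus either zero or the trace of a non-trivial element of $\Gamma'$ on our sheaf. Hence
\begin{equation}\label{eq:point}
y^{\rm cl}(E)=2\pi i\,e/|\Gamma'|+O(\tau),
\end{equation}
with no error term for the regular representation $\delta$.

(c) Tensoring $E$ with $\theta$, or with the line bundle of class $p_a$, amounts to adding $2\pi i$ to $\log U$, or to $\log Q_a$. These operations are isometries of $\hL_j$ that fix $\delta$. A power of each therefore just adds to $E$ the multiple of $\delta$ given by the degree. By (b), removing the stated linear function leaves polynomials in the logarithms that are periodic, hence constant.

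(d) If $y(\alpha)=0$, then by (c) $\alpha$ has degree zero for an ample class of $M_0$. Up to sign, the cycle of a real root is effective. So $\alpha$ is a real root in the representation ring of a single stabilizer $\Gamma'$. The dimension of such a root is non-zero, which contradicts \eqref{eq:point}.
\end{proof}

\subsection{Analytic continuation}
For $\mu$ in the value group, the \emph{chart} $\mu$ is the substitution $U=s^\mu e^{-x'}$ with $x'\in\C$. We continue to write $x$ for the variable. Statements made \emph{order by order} concern the coefficient of each $s^\lambda$, as a function of $x'$.

Suppose that $|U|$ lies between the radii of walls $j$ and $j+1$. A fixed point whose radius has valuation different from $\mu$ contributes finitely many terms to $\M_jf$ at each order. The other fixed points contribute series that converge, by Stirling's formula. So $y_j$ and $\vartheta_{\phi,j}$ are holomorphic in this region, order by order. Put
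\[
x_\rho=\mathsf u_\rho-\sum_iw_i\log|w_i|+2\pi ib_\rho,
\]
and let $x^0_\rho\in\C$ be its leading term in the chart of $\sigma$.

\begin{lemma}\label{lem:MB}
Order by order, $y_j\circ\iota_b$ is the analytic continuation of $y_{j-1}$ across wall $j$ along $\operatorname{Im}x=2\pi b$, and likewise for $\vartheta_{\phi,j}$. At a point $x^0=x_\rho^0$, the components orthogonal to all $\alpha_\rho$ with $x_\rho^0=x^0$ are holomorphic. The components along $\alpha_\rho$ are given by \eqref{eq:local}.
\end{lemma}

\begin{proof}
For $\sigma$ in the wall, consider the Mellin--Barnes integral
\[
-\frac1{2\pi i}\int_{\epsilon-i\infty}^{\epsilon+i\infty}Z_\sigma(E,f)\,U^u\,du,\qquad0<\epsilon<1/m.
\]
A summand of $E|_\sigma$ of weight $w$ is bounded on the contour by a power of $|u|$ times $\exp(-\pi|u|(\eta_\sigma-2|w-b|))$. So the integral converges for $E\in K_b$. Closing the contour to the right or to the left gives the contribution of $\sigma$ to $\M_{j-1}f$ or to $\M_jf$. This proves the first claim, and by Lemma~\ref{lem:window} also the second.

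Turning the ends of the contour shows that the integrals for the two adjacent windows have moderate growth at $x^0$. These bounds hold in sectors that together cover all directions. By Lemma~\ref{lem:window}, the component along $\alpha_\rho$ changes sign around $x^0$. It is therefore a convergent odd Laurent series in $(x-x^0)^{1/2}$, and it suffices to find its asymptotics for $x-x^0>0$.

Since $y_j(A^+_\rho)=0$, subtracting it gives
\begin{equation}\label{eq:loop}
y_{j-1}(\alpha_\rho)=-\frac1{2\pi i}\sum_{\text{all }u}\Res Z_\sigma(A_\rho^+,S_1)\,e^{-ux},
\end{equation}
and similarly for $u^2S_\phi$. Apply the identity $\Gamma(a)(1-e^{2\pi ia})=-2\pi i\,e^{\pi ia}/\Gamma(1-a)$ to the directions of negative weight. It shows that at each order the poles lie on a ray going to $+\infty$. So \eqref{eq:loop} is a loop integral, equal to $1/2\pi i$ times the inverse Laplace transform of $Z_\sigma(A^+_\rho,S_1)$ in the variable $-u$. Stirling's series and \eqref{eq:GT} give, for $|\arg(-u)|<\pi$,
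\begin{equation}\label{eq:asym}
Z_\sigma(A^+_\rho,S_\phi)\sim(2\pi)^{3/2}(-u)^{-3/2}\,e^{ux_\rho}\,(\phi,R(1/u)e_\rho).
\end{equation}
Watson's lemma for loop integrals replaces $(-u)^{-l-3/2}e^{ux_\rho}$ by $(x-x_\rho)^{l+1/2}/\Gamma(l+3/2)$. The result is \eqref{eq:local}.
\end{proof}

\subsection{The mirror curve}\label{sec:curve}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Put $U_\rho=e^{-x_\rho}\in\Lambda$; this depends only on the restriction of $\rho$ to $G_\sigma$. Consider
\[
P_i=\chi_i(e^{y_j}),\qquad D_{i,\phi}=\prod_\rho(U-U_\rho)\cdot d\chi_i|_{y_j}(\vartheta_{\phi,j}/dx),
\]
where the product runs over the irreducible representations of all $G_\sigma$. By Lemmas~\ref{lem:window} and~\ref{lem:MB}, the monodromy lies in the affine Weyl group. So in each chart these expressions glue to single-valued functions.

Near $x^0$ write $y=y^\perp+\frac12\sum y(\alpha_\rho)\alpha_\rho$, with $y^\perp$ holomorphic. The function $\chi_i(e^y)$ is even in each $y(\alpha_\rho)$. By \eqref{eq:local}, $y(\alpha_\rho)^2$ and $(x-x_\rho)\,y(\alpha_\rho)\,\vartheta_\phi(\alpha_\rho)/dx$ are power series in $x-x_\rho$. Hence $P_i$ and $D_{i,\phi}$ are holomorphic at $x^0$, order by order. By Lemma~\ref{lem:series}(c), at both ends of the chart each order is a Laurent series in $U^{\pm1/m}$ with finite polar part. So each order is a Laurent polynomial in $U^{1/m}$.

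Two neighbouring charts share an expansion $y_j$. All charts therefore give the same formal series in the monomials $s^\lambda U^e$. The expansion $y_0$ bounds the exponents $e$ from below, uniformly in $\lambda$, and $y_\ell$ bounds them from above. Thus $P_i$ and $D_{i,\phi}$ lie in $\Lambda[U^{\pm1/m}]$. Adding $2\pi i$ to $\log U$ sends $y$ to $wy+2\pi i\nu$, so the exponents lie in $(\varpi_i,\nu)+\Z$.

By Lemma~\ref{lem:series}(d), $\Sigma$ is defined and the $d\chi_i$ are generically independent on it. The $D_{i,\phi}$ then define rational forms $\vartheta_\phi$ on $\Sigma$.

Any $U_*\in\Lambda^*$ lies in some chart, in the residue disc of a complex number $x^0$. On this disc the identities above hold between power series in $x-x^0$ with coefficients of bounded valuation, so they can be re-expanded at $U_*$. In this way $y$ gives a branch of $\Sigma$ over $U_*$, on which $\vartheta_\phi$ has the expansion found above. The other branches over $U_*$ are its Galois translates. The branch is ramified only if $U_*$ is one of the $U_\rho$, and there \eqref{eq:local} holds. Since $(1,e_\rho)\ne0$, the curve is regular, with roots $\alpha_\rho$.
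\end{proof}

\subsection{The Bergmann kernel}
Let $\mathcal D$ be the space of forms on $\Sigma$ whose only poles are at the $q_\rho$, in the direction $\alpha_\rho$, and at their translates. By equivariance these poles have no residues. Let $\mathcal D_0$ be the subspace of holomorphic forms.

Let $V$ be the span of the forms $\partial_x^l\vartheta_\phi$, $l\ge0$. These are holomorphic over $U=0,\infty$, because $\vartheta_{\phi,0}/dx$ and $\vartheta_{\phi,\ell}/dx$ vanish there. By \eqref{eq:local}, each polar part occurs exactly once in $V$. Hence $\mathcal D=V\oplus\mathcal D_0$.

On forms without residues, put $\langle\omega,\omega'\rangle=\sum\Res(\int\omega,\omega')$. This pairing is skew and vanishes on exact forms.

\begin{lemma}\label{lem:V}
The space $V$ is isotropic, and a holomorphic form orthogonal to $V$ is zero. There is a Bergmann kernel with $V(B)=V$, and it satisfies \eqref{eq:rauch}.
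\end{lemma}

\begin{proof}
Use \eqref{eq:local} and $\Gamma(\frac12+a)\Gamma(\frac12-a)=(-1)^a\pi$ for $a\in\Z$. They show that $\langle\partial_x^l\vartheta_\phi,\partial_x^{l'}\vartheta_{\phi'}\rangle$ is a multiple of the coefficient of $z^{l+l'+1}$ in $\sum_\rho(\phi,R(z)e_\rho)(\phi',R(-z)e_\rho)$. This sum equals $(\phi,\phi')$, so $V$ is isotropic.

If $\omega\in\mathcal D_0$ is orthogonal to $V$, then $\omega(\alpha_\rho)$ vanishes identically near each $q_\rho$. On a connected component of $\Sigma$, the scalar components of $\omega$ are then invariant under all inertia groups over $U\ne0,\infty$. They descend to a cover of the line branched only at $0$ and $\infty$. This cover is rational, so $\omega=0$.

Take any Bergmann kernel $B'$. By symmetry, $V(B')$ is an isotropic complement to $\mathcal D_0$. So $V$ is the graph of a map $h:V(B')\to\mathcal D_0$ for which $\langle v,hv'\rangle$ is symmetric. If $v\perp\mathcal D_0$, then $hv\perp V$, and so $hv=0$. Hence $h$ is contraction with a symmetric tensor in $\mathcal D_0\otimes\mathcal D_0$. Adding the appropriate multiple of this tensor to $B'$ gives $B$.

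Comparing polar parts gives $B(\,\cdot\,,q)(\alpha_\rho)=2i\,\vartheta_{e_\rho}\,d\zeta_\rho$ at $q=q_\rho$, because $\vartheta_{e_\rho}(\alpha_\rho)=-2i\,d\zeta_\rho/\zeta_\rho^2+\cdots$. The operator $\partial_{x_1}+\partial_{x_2}$ removes the pole on the diagonal. It follows that the two sides of \eqref{eq:rauch} differ by a form that is holomorphic in the first variable. We check that this form is orthogonal to $V$. The form $B(\,\cdot\,,q)$ is, because $B$ reproduces each element of $V(B)$ from its polar part. So is its derivative in $q$. Finally $\partial_{x_1}B$ is exact, and $\vartheta_{e_\rho}\in V$. The difference therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
At $U=0$ we have $(-\partial_x)^l\vartheta_\phi=d\M(u^{l+1}S_\phi)$. So Theorem~\ref{thm:DOSS} and \eqref{eq:anc} give the stable cases. The case $(0,1)$ is the definition of $y$. For $(0,2)$, \eqref{eq:anc} gives
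\[
-(\partial_{x_1}+\partial_{x_2})\,d_1d_2F_{0,2}=\sum_\rho\vartheta_{e_\rho}\otimes\vartheta_{e_\rho}.
\]
The operator $\partial_{x_1}+\partial_{x_2}$ kills the polar part of $B$ and is injective on holomorphic bidifferentials at $U_1=U_2=0$. Now compare with \eqref{eq:rauch}.
\end{proof}

\subsection{Periods and the mirror map}\label{sec:periods}
Let $f\,dx$ be one of the forms considered here. Define a function $\widehat f(u)$, with values in the sectors of $\sigma$, by requiring for all $\rho$ that
\[
2\pi i\int_{x_\rho}^{+\infty}f(\alpha_\rho)\,U^{-u}\,dx=Z_\sigma(A_\rho^+,\widehat f\,).
\]
The integral is taken order by order in the chart of $\sigma$, as half of a loop integral around $x_\rho^0$, and is continued from $\operatorname{Re}u\ll0$. Orthogonality of characters solves these equations for $\widehat f$. The \emph{period} $\Pi(f)\in\HH$ is the coefficient of $u$ in the expansion of $\widehat f$ at $u=0$.

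Let $\mathcal F$ be the space of functions on $\Sigma$ that are regular except for simple poles at the $q_\rho$, in the direction $\alpha_\rho$, and at their translates. It contains $\omega/dx$ for $\omega\in\mathcal D_0$. It also contains the first order deformations of $y$ at fixed $x$, through regular curves, that are bounded at $U=0,\infty$. These are the deformations meant in Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Laplace inversion of \eqref{eq:loop} gives $\widehat y=S_1$, so
\[
\Pi(y)=\tau+\sum_ap_a\log Q_a.
\]
In the same way, $f=\partial_x^l\vartheta_\phi/dx$ has $\widehat f=\pm u^{l+2}S_\phi$, so its period is zero.

Let $f\in\mathcal F$, and choose $\phi$ so that $df-\vartheta_\phi$ is holomorphic. This form is orthogonal to $V$, so $df=\vartheta_\phi$ by Lemma~\ref{lem:V}. Since $f(\alpha_\rho)$ is odd, integration by parts gives $\widehat f=uS_\phi$, and so $\Pi(f)=\phi$. Thus $f$ is constant if $\Pi(f)=0$. This proves the last claim. Taking $f=\omega/dx$ shows that a holomorphic form with zero periods vanishes, so the periods determine $V(B)$ and hence $B$.
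\end{proof}

\section{Fixed curves}\label{sec:curves}

We now allow fixed curves. Such a curve $F$ is isomorphic to $(N_+\setminus0)/T$, a complete curve in a GIT quotient of $\X$. This quotient is again a crepant partial resolution of a du Val singularity, so $F\cong\mathbb P^1$. Let $\mathsf p$ be its point class; then $c_++c_-=-2\mathsf p$. The radius of $F$ is defined by the scalar part of $p|_F$. We define $A_e^\pm$ as before, for $e$ in the equivariant $K$-group of $F$. Write $A^\pm$ when $e=\mathcal O_F$, and let $\alpha\in\hL_{j-1}$ be the image of $A^+$.

\subsection{The $R$-matrix}
For type $D$ resolutions, a related calibration is carried out in \cite{BM,FL}.

\begin{lemma}\label{lem:RF}
The theory $\Omega$ is semisimple over $\Lambda$, and \eqref{eq:GT} holds at the isolated fixed points. For each fixed curve $F$ there are series $x_F$ and $q=Q^{[F]}\cdot(\text{unit})$, and series $v_0,v_1\in\C[[z,Q,\tau]]$ linear in $\phi$, such that order by order
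\begin{equation}\label{eq:bessel}
Z_F(A^+,S_\phi)\sim-\frac{2\pi}{u}\int_0^\infty\Big(v_0+v_1\frac qt\Big)e^{u(x_F+t+q/t)}\,\frac{dt}t .
\end{equation}
The stationary phase expansions of the right side at $t=\pm\sqrt q$ equal the right side of \eqref{eq:asym} for two idempotents $e_\pm$, with $x_\pm=x_F\pm2\sqrt q$.
\end{lemma}

\begin{proof}
In this proof $\tau$ ranges over all of $\HH$. A genus zero fixed map with its first marking on a fixed component consists of a map to that component with trees attached. The trees act as descendant inputs. So a point of the Givental cone of $\X$, restricted to the component and expanded at $z=0$, lies on the cone twisted by the normal bundle. This is \cite[Theorem~3.5(1)]{FanLee}, whose proof uses only the localization formula. Differentiating in $\tau$, we find that $S_\phi$ restricts to the twisted $S$-function of a vector $R_{\rm loc}^*(z)\phi$. Here $R_{\rm loc}$ is a symplectic power series in $z$, equal to $1$ at $Q=\tau=0$.

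Stirling's series gives $\Gamma(-uc_+)\Gamma(-uc_-)\sim2\pi(-u)^{2u\mathsf p-1}\Delta_F$ for $\operatorname{Im}u>0$. The operator $\Delta_F$ is the one that takes the twisted theory of $F$ to the untwisted one \cite{CG}. Thus $\Delta_FS_\phi|_F$ is the $S$-function $S^F_v$ of $\mathbb P^1$, at some parameters $(x_F,q)$, for a vector $v=v_0+v_1\mathsf p$. The series of the Bessel function $K_0$ gives
\[
\int_F\Gamma(1-2u\mathsf p)(-u)^{2u\mathsf p}S^F_v=-u\int_0^\infty\Big(v_0+v_1\frac qt\Big)e^{u(x_F+t+q/t)}\frac{dt}t,
\]
and \eqref{eq:bessel} follows.

The matrix $R_{\rm loc}$ intertwines the quantum connections, so $\Omega$ is semisimple. Let $R^{\rm tw}$ be the direct sum of the $R$-matrices of the twisted theories. The $R$-matrix of $\mathbb P^1$ is given by stationary phase \cite{Gi}. So by \cite{CG,Ts} the remaining claims hold with $R_{\rm loc}R^{\rm tw}$ in place of $R$. Both matrices solve the quantum differential equation and satisfy the divisor equation. Hence $R=R_{\rm loc}R^{\rm tw}D$, where $D=\exp\sum_lD_lz^{2l-1}$ is diagonal in the basis of idempotents and has complex coefficients. We must show that $D=1$.

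Passing to an \'etale neighbourhood of $o$ in $X_0\git T$ changes no fixed map and only refines the Novikov variables. So we may assume that each $F$, viewed in a GIT quotient, has a transversal divisor. Then $[F]$ is primitive, and $q$ is not a square in the fraction field of $\C[[Q,\tau]]$. Both $R$ and $R_{\rm loc}R^{\rm tw}$ are invariant under $\sqrt q\mapsto-\sqrt q$, which exchanges the two idempotents of $F$. So $D$ is a scalar on their span.

By Mumford's formula, such a scalar multiplies the twisted theory of $F$ by $\exp\sum_lD_l'\operatorname{ch}_{2l-1}(\mathbb E)$. Here $\mathbb E$ is the Hodge bundle and $D'_l$ is a non-zero multiple of $D_l$. Now set $Q=\tau=0$. There $R_{\rm loc}=1$ and $\Omega$ is the sum of the twisted theories in degree zero, so $D$ acts trivially on each of them. For an isolated point this gives $D=1$, by uniqueness of the $R$-matrix. For $F$ we have $\Omega_{g,1}(\mathsf p)=\pm\lambda_g$. The class $\lambda_g\operatorname{ch}_{2g-3}(\mathbb E)$ is a non-zero multiple of $\lambda_g\lambda_{g-1}\lambda_{g-2}$, which is non-zero. So all $D_l$ vanish, by induction on $l$.
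\end{proof}

\subsection{Crossing the wall}\label{sec:curvewall}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
The window isomorphisms, Lemma~\ref{lem:series}, the Mellin--Barnes integrals and \eqref{eq:loop} carry over with the same proofs. Distinct components of a wall give orthogonal roots. So we only need to redo the local analysis along $\alpha$, near the leading term $x^0$ of $x_F$.

A class $E$ in a window has rank zero and a single weight along $F$. It therefore restricts to a multiple $c$ of a point class, and $(E,\alpha)=-c$. Classes orthogonal to $\alpha$ thus lie in both windows, and their components are holomorphic at $x^0$. To move $E$ to the next window, subtract $cA^+_{\rm pt}$. The image of $A^+_{\rm pt}$ is a point class, which lies in $\Z\delta$. So the monodromy around $x^0$ is a translation by a multiple of $\alpha$, and belongs to the affine Weyl group. Order by order, $y(\alpha)$ is then an integer multiple of $\log(x-x^0)$ plus a meromorphic function, and $\vartheta_\phi(\alpha)$ is meromorphic.

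Put
\[
\mathsf x=x-x_F=t+q/t,\qquad\mathsf w=t-q/t,\qquad\mathsf l=\log(t/\sqrt q).
\]
Let $\partial^{-1}$ denote integration in $\mathsf x$ from $t=\sqrt q$. Applying Watson's lemma to \eqref{eq:bessel} gives $y(\alpha)=\Phi_1$ and $\vartheta_\phi(\alpha)=-\Phi_\phi''dx$, where
\[
\Phi_\phi=-2i\,v_0(-\partial^{-1})\,\mathsf l-i\,v_1(-\partial^{-1})\,\mathsf w .
\]
The operator $\partial^{-1}$ preserves $\C[\mathsf x,q]\,\mathsf l+\C[\mathsf x,q]\,\mathsf w$ and raises degrees. So $\Phi_\phi=a(\mathsf x)\mathsf l+b(\mathsf x)\mathsf w$ with power series $a$ and $b$.

By the previous paragraph, $a''=0$. For $\phi=1$ the series $a$ is an integer, and it equals $-2$ because $v_0$ has constant term $(-1)^{-1/2}=-i$. Hence
\[
\sqrt q\,\big(e^{-y(\alpha)/2}\pm e^{y(\alpha)/2}\big)=t\,e^{-b\mathsf w/2}\pm(q/t)\,e^{b\mathsf w/2}.
\]
By symmetry under $t\leftrightarrow q/t$, this is a power series in $\mathsf x$ for the upper sign, and $\mathsf w$ times one for the lower sign. Also $\mathsf w^3\vartheta_\phi(\alpha)/dx$ is a power series in $\mathsf x$, and $\mathsf w^2=(x-x_+)(x-x_-)$. It follows that $P_i$ and $D_{i,\phi}$ are holomorphic at $x^0$, provided that the product defining $D_{i,\phi}$ includes $U_\pm=e^{-x_\pm}$.

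These formulas also describe the branches of $\Sigma$ over the residue disc of $x^0$. They ramify at $x_\pm$, where $y(\alpha)\in2\pi i\Z$. The series $a$ and $b$ do not depend on the sign of $\sqrt q$. So the last claim of Lemma~\ref{lem:RF} gives \eqref{eq:local} at both points. The proofs of (i) and (ii) now go through unchanged.

For (iii), the periods attached to $F$ are the constant terms of $f(A^+)$ and $f(A^-)$ on the inner and outer sides of the wall. By \eqref{eq:loop} and its analogue for $A^-$, they are residues at $u=0$. They vanish on $V$. For $f=y$ they equal $\int_F(p\log Q)/c_\pm$, up to additive constants. For $f\in\mathcal F$ with $df=\vartheta_\phi$, oddness fixes the constant of integration and they equal $\int_F\phi/c_\pm$. These two numbers determine $\phi|_F$, since $1/c_++1/c_-=2\mathsf p$. The argument of Section~\ref{sec:periods} therefore applies.
\end{proof}

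\section{The orbifolds $[\C^3/G]$}\label{sec:quot}

Let $G\subset U(2)$ and $\X=[\C^3/G]$, with weights $(2,-1,-1)/n_G$. There is one fixed point, and $H=G\cdot\C^*\subset GL(2,\C)$. The character $\theta$ is trivial on $G$ and sends a scalar $\lambda$ to $\lambda^{-n_G}$. We have $M_0=[\C^2/\Gamma]$, so $\hL$ is the representation ring of $\Gamma$, and $\alpha_\rho=\rho|_\Gamma$. By Section~\ref{sec:roots}, $\nu$ is the fundamental weight of the node $\theta^{-1}|_\Gamma$ of the McKay graph. It is zero if this character is trivial.

\begin{proof}[Proof of Theorem~\ref{thm:quot}]
\emph{The family.} The surface $M_0$ contains no complete curve. So by Lemma~\ref{lem:series}(c), $y$ is bounded at $U=0$. The surface $M_1$ contains one, namely $[\mathbb P^1/(\Gamma/\pm1)]$. It corresponds to the central node, and $\theta$ has degree $\pm2n_G/|\Gamma|$ on it. At infinity $y$ therefore grows like a Weyl conjugate of $(2n_G/|\Gamma|)\varpi_*\log U$. This gives \eqref{eq:family}.

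The connected group $T$ lifts to any projective crepant resolution, which is then admissible. The coarse spaces of its two outer quotients map to those of $M_0$ and $M_1$, and a power of $\theta$ is pulled back under these maps. The class of $\theta$ in the local class group is unchanged. So the same bounds and congruences hold.

\emph{The discriminant.} Return to $[\C^3/G]$ and set $\tau=0$, so that $\Sigma$ is a complex curve. We have $(\varpi_*,\varpi_*)=|\Gamma|/4$, and $(\varpi_i,\varpi_*)$ decreases linearly to zero along each arm of the diagram. Hence $2\sum d_i=n_G(r+1)/2$.

This is also the number of branch points. Indeed, an irreducible representation of $H$ consists of one of the $r+1$ irreducible representations of $\Gamma$ and a weight of the scalars with prescribed parity. Twisting by $\theta$ shifts this weight by $n_G$. So $G$ has $n_G(r+1)/2$ irreducible representations.

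The Jacobian of $(\chi_1,\dots,\chi_r)$ is the Weyl denominator. Along $\Sigma$ its $i$-th row is $O(U^{d_i})$ at infinity, so its square is a non-zero polynomial in $U$ of degree at most $2\sum d_i$. Each branch point contributes a zero. Hence the degree is exactly $2\sum d_i$, and there are no other zeros.

\emph{The mirror map.} Let $\dot P$ be a tangent vector to the family \eqref{eq:family}, and put $f=(d\chi)^{-1}\dot P$. By Cramer's rule, $f$ is bounded at $U=0,\infty$ and regular away from the branch points. Near these, $y^\perp$ and the $y(\alpha_\rho)^2$ are local coordinates on the quotient of the torus by $W$. So $f\in\mathcal F$. A constant element of $\mathcal F$ is orthogonal to all $\alpha_\rho$, hence zero. By Section~\ref{sec:periods}, the map $\dot P\mapsto\phi=\Pi(f)$ is injective.

The value of $f(\alpha_\rho)$ at $U=0$ is $-\frac1{2\pi i}\Res_{u=0}Z(A^+_\rho,uS_\phi)$. It has the form $\sum_{(k)}\kappa_k\phi_k\chi_\rho(k^{-1})$, where $\kappa_k\ne0$ if $k$ has age two. It depends only on $\rho|_\Gamma$, so only elements of $\Gamma$ can contribute, and these have age at most one. Thus $\phi$ has no component of age two.

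On the other hand, $U\partial_Uy$ has period $1$, and $\partial y/\partial\tau_k$ has period $\mathbf 1_k$. So the formal map in the statement has invertible differential.

For complex coefficients near $a(0)$, the period of $y$ is a loop integral along a fixed contour, and $y$ is a convergent Puiseux series at $U=0$. The period is therefore holomorphic in the coefficients. Its components of age at most one invert our formal map, which consequently converges.
\end{proof}

\begin{example}
Let $G=\Z_4$ act by scalars on $\C^2$. The weights are $(\frac12,-\frac14,-\frac14)$, the type is $A_1$, $\nu=0$ and $d_1=2$. After rescaling $U$, the curve is
\[
Y+Y^{-1}=a_{\frac12}+a_{\frac14}U+U^2 .
\]
Formula \eqref{eq:Z} gives $y^{\rm cl}(\alpha_\rho)=i(\pi\pm\tau_{\frac12})$, so $a_{\frac12}=\mp2\sin(\tau_{\frac12}/2)$. These are the curve and the mirror map of the symmetric case in \cite{BC}. Inverting $T$ replaces $U$ by $1/U$ and gives the asymmetric case at framing $1$, the setting of their disc theorem.
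\end{example}

\begin{example}
Let $G$ be the product of the binary icosahedral group with the scalars $\mu_7$. The type is $E_8$, $n_G=14$ and $\nu=0$. The numbers $(\varpi_i,\varpi_*)$ are $30,\,15,\,20,\,10,\,24,\,18,\,12,\,6$. So the eight characters are set equal to polynomials of degrees at most $7,\,3,\,4,\,2,\,5,\,4,\,2,\,1$. After rescaling $U$ there remain $35$ coefficients. Of the $63$ conjugacy classes of $G$, exactly $35$ have age one.
\end{example}

\appendix
\section{Cancellation of poles}

\begin{proof}[Proof of Proposition~\ref{prop:poles}]
Fix a rational number $u_0=e/m$ with $m>1$. We express $Z(E,S_\phi)$ near $u_0$ as the integral of a class with compact support. We restore the equivariant parameter $\lambda$ of $T$, so that $u=\lambda/z$. We may assume that $\phi$ is a homogeneous, non-localized class.

\emph{The moduli space.} Let $\mathcal E=[((\C^2\setminus0)\times\X)/\C^*]$, where $\C^*$ acts with weights $(m,1)$ on $\C^2$ and through $t\mapsto t^e$ on $\X$. This is a bundle over $\mathbb P(m,1)$. Away from the stacky point $\infty$ it is $\C\times\X$, with coordinate $\zeta$ on $\C$. Its fibre over $\infty$ is $[\X/\mu_m]$. The section that is constant near $\infty$ with value $p$ is $\zeta\mapsto\zeta^{u_0}\cdot p$.

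Let a second $\C^*$ rotate $\zeta$ with weight $z$ and fix the fibre over $0$. On the fibre over $\infty$, the group $T\times\C^*$ acts through $T$ with parameter $\lambda-u_0z$. Let $T_0$ be the subtorus on which this parameter vanishes.

Consider genus zero twisted stable maps to $\mathcal E$ that have degree one over the base, a marking over $\infty$, and no component in the fibre over $\infty$. At the other markings insert the push-forwards of $\phi/z$ and $\tau/z$ from the fibre over $0$. Evaluation at $\infty$ takes values in the smooth stack $\mathfrak Y$ of pairs $(p,\gamma)$, where $\gamma$ is an automorphism of $p$ in $[\X/T]$ with $\theta(\gamma)=e^{2\pi iu_0}$.

A $T_0$-fixed map consists of the closure of a constant section and a tree in the fibre over $0$. The limit of $\zeta^{u_0}\cdot p$ at $\zeta=0$ must exist. So $p\in\X^+$ if $u_0>0$, and $p\in\X^-$ if $u_0<0$.

Evaluation at $\infty$ is proper on the $T_0$-fixed locus. Indeed, the space of all stable maps of a given degree is proper over the space of sections of the associated $X_0$-bundle. An invariant section of that bundle is determined by its value at $\infty$, which ranges over a closed subscheme. Finally, the absence of components over $\infty$ is an open and closed condition on fixed maps, since smoothing a node there has non-zero weight.

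Localization with respect to $T_0$ thus defines the push-forward $A$ of the virtual class to $\mathfrak Y$, summed over degrees and insertions. Its coefficients are regular along $\lambda=u_0z$. It is supported over $\X^+$ if $u_0>0$, and over $\X^-$ if $u_0<0$.

\emph{Localization.} The isolated fixed points of $\mathfrak Y$ are the pairs $(\sigma,\gamma)$ with $\gamma=k^{-1}e^{2\pi iu_0\mathsf t}$ and $k\in G_\sigma$. As in the usual graph space, the trees over $0$ contribute the component $(\sigma,k)$ of $Q^{-p/z}S_\phi$. The constant section has Novikov weight $Q^{u_0p|_\sigma}$.

Put $a_i=c_i-w_iu$ and $n_i=\lfloor w_iu_0-c_i\rfloor+1$. The deformations of the section in the $i$-th direction are the monomials $\zeta^{c_i+l}$ with $0\le l<n_i$, of weight $-z(a_i+l)$. If $n_i<0$, the same monomials with $n_i\le l<0$ are its obstructions. So the localization contribution of $(\sigma,\gamma)$ to $A$ is
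\[
\frac1{|C(k)|}\,Q^{(u_0-u)p|_\sigma}\,(S_\phi)_{\sigma,k}\prod_i(-z)^{-n_i}\frac{\Gamma(a_i)}{\Gamma(a_i+n_i)},
\]
up to a constant and a power of $z$ that are locally constant on $\mathfrak Y$.

At $u=u_0$ the number $a_i+n_i$ lies in $(0,1]$ and depends only on the $i$-th eigenvalue of $\gamma$. Hence $\prod_i\Gamma(a_i+n_i)$ is the restriction of a characteristic class on $\mathfrak Y$, which is a power series in $u-u_0$. Moreover, since $\sum w_i=0$, the number $\sum n_i+\age k=\sum(a_i+n_i)$ is locally constant on $\mathfrak Y$.

Similarly, $Q^{(u-u_0)p|_\sigma}$ is the restriction of the class $Q^{p/z}$ on the fibre over $\infty$. The character $\chi_E(\gamma e^{2\pi i(u-u_0)\mathsf t})$ is the restriction of the $\gamma$-twisted Chern character of $E$, which is supported on the support of $E$.

Multiply $A$ by these three classes and by a suitable locally constant function, and put $z=1$. The contribution of the points over $\sigma$ becomes $u^{\deg\phi}Z_\sigma(E,S_\phi)$. For a fixed curve, the tangent direction has $n_i=1$, and its factor $(-za_i)^{-1}=1/c_1(F)$ is replaced by integration over $F$. This gives $u^{\deg\phi}Z_F(E,S_\phi)$.

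In each of the three cases of the proposition, the product is supported over the proper stack $\X^+\cap\X^-$. Its integral is therefore a power series in $u-u_0$. By the localization formula, this integral equals $u^{\deg\phi}Z(E,S_\phi)$.
\end{proof}

\end{document}
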